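\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\s{\mathfrak s}
\def\m{\mathfrak m}
\def\lev{\mathfrak l}
\def\ghat{\hat{\mathfrak g}}
\def\W{\mathcal W}
\def\Wb{\bar{\mathcal W}}
\def\cO{\mathcal O}
\def\OS{\bar{\mathcal O}_S}
\def\bM{\mathbf M}
\def\bL{\mathbf L}
\def\F{\mathsf F}
\def\o{\otimes}
\def\<{\langle}
\def\>{\rangle}
\def\ka{\varkappa}
\def\Hs#1{H^{\frac\infty2+#1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}
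\DeclareMathOperator{\Vir}{Vir}

\begin{document}

\title[Semi-infinite cohomology and the spectrum of $\W$-strings]
{Semi-infinite cohomology of $\W$-algebras\\ at rational central charge, tilting modules\\ and the spectrum of $\W$-strings.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the semi-infinite cohomology of the principal $\W$-algebra of any simple Lie algebra
when one of the two coefficient modules belongs to a minimal model. If the other is a Fock module,
the cohomology is either zero or an exterior algebra, and we determine its ghost numbers for every momentum.
This extends the Lian--Zuckerman theorem to all principal $\W$-algebras, and proves the description of the spectrum
of $\W$-gravity proposed by Bouwknegt, McCarthy and Pilch.

More generally, if the other module comes from the $\W$-algebra of a Levi subalgebra, the cohomology is a sum
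of semi-infinite cohomologies of that smaller $\W$-algebra. In particular, for every $N$ the spectrum of the critical $\W_N$-string
is a sum of spectra of bosonic strings coupled to the unitary minimal model $(N,N+1)$, as was conjectured in the early 1990s.

Both results rest on a comparison theorem. For nondegenerate highest weights, the semi-infinite cohomologies of the affine Lie algebra
and of the $\W$-algebra agree under the Drinfeld--Sokolov reduction, because they count the same tilting modules.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction.}

Two modules over the Virasoro algebra with central charges $c$ and $26-c$ are paired by semi-infinite cohomology \cite{Fe,FGZ}.
The result is the space of physical states of two-dimensional gravity coupled to matter. The basic computation at rational
central charge is due to Lian and Zuckerman \cite{LZ}. If the first module belongs to a minimal model and the second is a Fock module,
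the cohomology is nonzero for a discrete set of momenta, and it occurs in arbitrarily large positive and negative ghost numbers.
I.~Frenkel and Styrkas \cite{FS} adapted this computation to their modified regular representation of the Virasoro algebra.
At generic central charge they found the same cohomology as for affine $\mathfrak{sl}_2$. They asked whether the quantum
Drinfeld--Sokolov reduction explains the coincidence, and they pointed to higher rank and to non-generic levels as the next steps.

For the principal $\W$-algebra of a simple Lie algebra $\g$, the corresponding cohomology is the spectrum of $\W$-strings.
Three predictions about it were made in the early 1990s. The first is that it agrees with the semi-infinite cohomology of the affine
Lie algebra $\ghat$, that is, with the spectrum of the $G/G$ model \cite{ASY,Sa}. The second is an analogue of the Lian--Zuckerman theorem.
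Bouwknegt, McCarthy and Pilch worked it out for $\mathfrak{sl}_3$ and momenta obeying the Seiberg bound \cite{BMP1}, and put forward the
general answer for simply-laced $\g$ \cite{BMP2}. The third is that the critical $\W_N$-string, in its realization by many scalar fields, is the
ordinary bosonic string coupled to the minimal model $(N,N+1)$ \cite{DDR,LPSX,BBPR}. The case $N=3$ was studied in detail in \cite{FW,LPWX}.
To our knowledge none of the three has been proved beyond the Virasoro case. Dhillon \cite{D} constructed a semi-infinite pairing for all $\g$
by categorical methods, and showed that it makes Verma modules dual to Verma modules. The predictions concern simple modules and Fock modules,
and in higher rank a Fock module is usually neither a Verma module nor the dual of one.

In this paper we prove the second and third predictions, and the first one for simple modules with nondegenerate highest weight.
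Let $\W$ and $\Wb$ be the $\W$-algebras at the shifted levels $\ka>0$ and $-\ka$. Write $H_-$ for the ``minus'' Drinfeld--Sokolov reduction.
Our first result (Theorem \ref{thm:comparison}) is the isomorphism
\begin{equation}\label{eq:i1}
\Hs{\bullet}\bigl(\W;H_-L\o H_-N\bigr)\cong \Hs{\bullet}\bigl(\ghat;L\o N\bigr).
\end{equation}
Here $L$ is any simple $\ghat$-module with nondegenerate highest weight, and $N$ is any module in the opposite block.
Every $\Wb$-module of finite length in the corresponding block has the form $H_-N$.

Next, let $\bL(\lambda)$ be a minimal series module over $\W$, and let $F_\mu$ be the Fock module over $\Wb$ with momentum $\mu$.
We show (Theorem \ref{thm:LZ}) that the cohomology of $\bL(\lambda)\o F_\mu$ vanishes unless $-\mu$ is linked to a Weyl conjugate
of $\lambda$, and that in the linked case
\begin{equation}\label{eq:i2}
\Hs{g(\mu)+i}\bigl(\W;\bL(\lambda)\o F_\mu\bigr)\cong\textstyle\bigwedge^i\C^r,\qquad i\in\Z,\quad r=\operatorname{rank}\g .
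\end{equation}
The integer $g(\mu)$ counts with signs the factors of the Kac determinant that vanish at $\mu$. If $\g$ is simply-laced,
$\ka=p/q$, and $\mu=a+\ka b$ with integral weights $a,b$, then
\begin{equation}\label{eq:i3}
g(\mu)=-\sum_{\alpha>0}\left(\left\lfloor\frac{(a,\alpha)}p\right\rfloor+\left\lfloor\frac{(b,\alpha)}q\right\rfloor\right).
\end{equation}

The Fock module is the simplest example of a module restricted from the $\W$-algebra of a Levi subalgebra $\lev\subset\g$.
For every such module $N$ in the category $\cO$ we prove (Theorem \ref{thm:Levi}) an analogue of Kostant's theorem,
\begin{equation}\label{eq:i4}
\Hs{i}\bigl(\W(\g);\bL(\lambda)\o\Res N\bigr)\cong
\bigoplus_{\lambda'}\Hs{i-\sigma(\lambda')}\bigl(\W(\lev);\bL_\lev(\lambda')\o N\bigr),
\end{equation}
with an explicit set of weights $\lambda'$ and explicit shifts $\sigma(\lambda')$. Taking for $\bL(\lambda)$ the trivial module, and for
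$\lev$ a Levi subalgebra of semisimple rank one, we obtain the third prediction. The no-ghost theorem of the bosonic string then applies
to every summand (Corollary \ref{cor:critical}).

The proofs use no explicit formula for the differential. They use only the cohomology of a Verma module paired with a dual Verma module.
A tilting module has filtrations by modules of both kinds, so its cohomology is forced into a single ghost number. It follows that both
sides of \eqref{eq:i1} count the copies of one tilting module in the minimal tilting complex of $N$. The same argument, applied to tilting
modules for $\lev$, deduces \eqref{eq:i4} from \eqref{eq:i2}. The duality between simple and tilting modules at opposite levels goes back to
Arkhipov and Soergel \cite{So}. To pass from \eqref{eq:i1} to \eqref{eq:i2} we use twisting functors, following Arakawa's work on two-sided
BGG resolutions \cite{A3}.

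In Section 1 we specify what we mean by a BRST charge, compute the cohomology of Verma modules, and construct a charge for every $\g$,
so that the results are unconditional. Section 2 contains the comparison theorem, Section 3 treats Fock modules, and Section 4 treats
Levi subalgebras and critical strings. In Section 5 we return to the regular representation and the Verlinde algebra, and we say what is left unproved.

\section{Semi-infinite cohomology of $\W$-algebras.}

\subsection{Highest weight modules.}
Let $\g$ be a simple Lie algebra of rank $r$, with Cartan subalgebra $\h$, roots $\Phi\supset\Phi_+$, root lattice $\mathbf Q$ and Weyl group $W$.
We identify $\h$ with $\h^*$ by the normalized invariant form, and put
$$n_+=|\Phi_+|,\qquad n_0=n_++r.$$
Fix a real number $\ka>0$, and set $k=\ka-h^\vee$ and $\bar k=-\ka-h^\vee$. A bar will refer to the level $\bar k$.

The universal principal $\W$-algebra $\W$ is the Drinfeld--Sokolov cohomology $H_{DS}(V)$ of the affine vertex algebra $V$ of level $k$.
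It is freely generated by fields $w_1,\dots,w_r$ of weights $d_i$, with $\sum(d_i-1)=n_+$. Its Zhu algebra is the polynomial ring in the
zero modes $z_i$ of the $w_i$, and it is identified with the center $Z$ of $U(\g)$. Namely, an element of $Z$ is a cocycle in the Zhu algebra
of the Drinfeld--Sokolov complex, and it corresponds to its cohomology class \cite{A2,DSK}.
Let $\chi_\lambda$ be the character of $Z$ on the Verma module with highest weight $\lambda-\rho$. Thus $\chi_{w\lambda}=\chi_\lambda$ for $w\in W$,
and $\chi_\lambda(z^\top)=\chi_{-\lambda}(z)$, where $\top$ is the antipode.

A $\W$-module lies in the category $\cO$ if it is the sum of finite-dimensional generalized eigenspaces of $L_0$, with eigenvalues bounded below
in each coset of $\Z$. We write $\bM(\lambda)$ for the Verma module induced from $\chi_\lambda$, and $\bL(\lambda)$ for its simple quotient.
The dual Verma module $\bM^\vee(\lambda)$ is the contragredient of $\bM(-\lambda)$. The Zhu algebra acts on the top of each of these modules
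by $\chi_\lambda$.

Let $S$ be the ring of formal power series on $\h^*$ at the origin, $\m$ its maximal ideal, and $\xi$ the tautological $S$-point of $\h^*$.
A \emph{family} is a graded $\Wb\o S$-module whose graded pieces are free of finite rank over $S$. We have the families $\bar\bM_S(\mu)$ and
$\bar\bM^\vee_S(\mu)$, with top $S$ on which $Z$ acts by $\chi_{\mu+\xi}$. By Nakayama's lemma, any family with this top whose reduction
modulo $\m$ is a Verma module, or a dual Verma module, is isomorphic to the corresponding one of these two.

\subsection{The BRST complex.}
Let $\mathcal G$ be the ghost system generated by odd fields $b_i,c^i$ of weights $d_i,1-d_i$ and ghost numbers $-1,1$, with
$b_i(z)c^j(w)\sim\delta_{ij}/(z-w)$. Put $\mathbb B=\W\o\Wb\o\mathcal G$.

We filter $\mathbb B$ by giving $w_i$ and $\bar w_i$ the degree $2d_i-1$, $b_i$ the degree $2d_i-2$, and $c^i$ the degree $2-2d_i$.
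The same degrees are given to their derivatives. A monomial of weight $n$ with $j$ derivatives, $l$ factors $w$ or $\bar w$, and $m$ factors $b$
has degree $2n-2j-l-2m$. It follows that $\gr\W$ and $\gr\Wb$ are commutative. It also follows that every element of weight $1$
and ghost number $1$ lies in $\F_1\mathbb B$.

\begin{defn}
A \emph{BRST charge} is an element $Q\in\mathbb B$ of weight $1$ and ghost number $1$ with the following properties.
\begin{enumerate}
\item[(Q1)] $Q_{(0)}Q$ is a total derivative, so that $\mathbf d=Q_{(0)}$ squares to zero.
\item[(Q2)] $Q\equiv\sum_i c^i(w_i+\bar w_i)\bmod \F_0\mathbb B$, for some choice of the generators.
\item[(Q3)] For every $z\in Z$, the element $z\o1-1\o z^\top$ is a coboundary in the Zhu algebra of $\mathbb B$.
\end{enumerate}
For a $\W$-module $X$ and a $\Wb$-module $N$, the cohomology of $(X\o N\o\mathcal G,\mathbf d)$ in ghost number $i$ is denoted by
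$\Hs{i}(\W;X\o N)$.
\end{defn}

For $\mathfrak{sl}_2$ the usual charge has these properties, and (Q3) says that the total $L_0$ is exact. In general (Q3) is the mass-shell
condition. For the explicit charges of type $\mathfrak{sl}_3$ see \cite{TM,BLNW,BMP3}. All our theorems hold for any BRST charge.

The next statement is a version of the reduction theorems of \cite{FGZ,BMP3}.

\begin{prop}\label{prop:reduction}
Let $(X,N)$ be either $(\bM(\lambda),\bar\bM_S^\vee(\mu))$ or $(\bM^\vee(\lambda),\bar\bM_S(\mu))$.
If $-\mu\notin W\lambda$, then $\Hs{\bullet}(\W;X\o N)=0$. If $-\mu\in W\lambda$ and $\mu$ has trivial stabilizer in $W$,
then this cohomology is one-dimensional and lies in ghost number $n_0$.
\end{prop}

\begin{proof}
The complex is graded by conformal weight, and its pieces are free of finite rank over $S$. We first show that all pieces except the lowest are acyclic.
By Nakayama's lemma we may reduce modulo $\m$. By symmetry we may then assume that $X$ is a Verma module and $N$ a dual Verma module.

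Filter $X$ by giving the top the degree $0$, and each mode of $w_i$ the degree $2d_i-1$. Then $\gr X$ is the polynomial ring in the $w_{i,-n}$, $n>0$,
and the modes $w_{i,n}$ with $n\ge0$ act on it by zero. Give $N$ the dual filtration. The adjoint of $\bar w_{i,n}$ is $\pm\bar w_{i,-n}$ plus modes of
the elements $L_1^j\bar w_i$, $j>0$, which have lower degree. Hence $\gr N$ is a polynomial ring on which the $\bar w_{i,n}$ act as the partial
derivatives for $n>0$, and as zero for $n\le 0$. Finally, $\mathcal G$ is freely generated by the modes $b_{i,-n}$, $c^i_{-n}$ with $n>0$ and the $c^i_0$,
acting on a vector of ghost number $\sum(d_i-1)=n_+$.

By (Q2), $\mathbf d$ raises the total filtration by at most one, and its symbol is
$$\sum_i\sum_{n>0}\bigl(c^i_n\,w_{i,-n}+c^i_{-n}\,\bar w_{i,n}\bigr).$$
This is the sum of a Koszul differential and a de Rham differential, in separate variables. Its cohomology lies in the lowest weight, which proves our claim.

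The lowest piece is obtained by base change from the complex $K=Z\o Z\o\bigwedge[c_0^1,\dots,c_0^r]$, which occupies the ghost numbers $n_+,\dots,n_0$.
The symbol of its differential is $\sum c^i_0(z_i+\bar z_i)$. So $K$ is a free resolution of a quotient ring of $Z\o Z$ of Krull dimension $r$,
placed in ghost number $n_0$. By (Q3), this ring is a quotient of the domain $Z\o Z/(z\o1-1\o z^\top)\cong Z$, and therefore equals it.
Since $\chi_{\mu+\xi}:Z\to S$ is flat, the cohomology is $\C_{-\lambda}\o_ZS$ in ghost number $n_0$, where $Z$ acts on $\C_{-\lambda}$ by $\chi_{-\lambda}$.
This is zero if $-\mu\notin W\lambda$. If $\mu$ has trivial stabilizer, then $S$ is the completion of $Z$ at $\chi_\mu$, and the second statement follows.
\end{proof}

\subsection{Construction of BRST charges.}
The charge is obtained from the affine one by splitting off free fields and then removing them by homological perturbation.
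The splitting is a vertex algebra version of Losev's decomposition theorem \cite{Lo}. This subsection is used only to make the later statements unconditional.

Let $e,2\rho^\vee,f$ be a principal $\mathfrak{sl}_2$-triple, let $\g=\bigoplus\g_j$ be the grading by $\rho^\vee$, and put $\psi=(f,\cdot)$.
For $x\in\g_j$ we give the current $x$ and the ghosts $b_x,c^x$ the weights $1-j$, $1-j$, $j$. We filter by giving $x-\psi(x)$, $b_x$, $c^x$ the degrees
$1-2j$, $-2j$, $2j$. In $\bar V$ we use $-\psi$ instead of $\psi$. These characters are conjugate under the torus, so this changes neither $\Wb$
nor the identification of its Zhu algebra.

For a filtered vertex algebra $A$, let $\tilde A$ be the $t$-adic completion, in each weight and degree, of the Rees algebra $\bigoplus_j\F_jA\,t^j$.
It is the inverse limit of the vertex algebras $\tilde A/t^m$. All elements and maps below are homogeneous.

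The symbols $u_x$ of the elements $x-\psi(x)$ satisfy $[{u_x}_\lambda u_y]=\psi([x,y])$. This form has radical $\g^f$ and is nondegenerate on
$\s=[e,\g]$. Thus $\gr V=\mathcal D\o\mathcal C_0$. Here $\mathcal D$ is the $\beta\gamma$-system generated by $\s$, and $\mathcal C_0$ is the
commutative algebra freely generated by elements $u_i$ of weight $d_i$, corresponding to a basis of $\g^f$.

\begin{lem}\label{lem:Darboux}
There is an isomorphism $\tilde V\cong\mathcal D\,\hat\o\,\mathcal C$ lifting this decomposition, where $\mathcal C$ is flat over $\C[t]$ and
$\mathcal C/t\mathcal C=\mathcal C_0$.
\end{lem}

\begin{proof}
Suppose that lifts $\phi_x$ of the $u_x$, $x\in\s$, satisfy
$$[{\phi_x}_\lambda\phi_y]\equiv\psi([x,y])+t^mE_\lambda(x,y)\bmod t^{m+1}.$$
By skew-symmetry and the Jacobi identity, $E$ is a $2$-cocycle of the abelian Lie conformal algebra $\C[\partial]\s$ with coefficients in $\gr V$.
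If it is a coboundary, we can remove it by changing the $\phi_x$ in order $t^m$.

The complex in question is the quotient of the basic complex by the image of $\partial$ \cite{BKV}. The nonnegative modes of the $u_x$ act on the polynomial
space $\mathcal D$ as its partial derivatives. So the basic complex is the de Rham complex of $\mathcal D$, tensored with $\mathcal C_0$.
Contraction with the Euler field gives a homotopy which commutes with $\partial$. Hence the quotient complex is exact in positive degrees,
and the embedding of $\mathcal D$ lifts to all orders.

The nonnegative modes of the lifts act locally nilpotently on each $\tilde V/t^m$. By the Stone--von Neumann theorem, $\tilde V/t^m$ is then the tensor
product of $\mathcal D$ and its commutant, as in \cite{GS}.
\end{proof}

We call $(\mathcal F,Q_{\mathcal F})$ \emph{contractible} if $\mathcal F$ is the free field algebra generated by a finite-dimensional superspace $U$,
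and $Q_{\mathcal F}$ is a quadratic element whose zero mode is an acyclic differential on $U$. Recall that for any vertex superalgebra $A$, the
$0$-th product makes $A/\partial A$ a Lie superalgebra.

\begin{lem}\label{lem:splitting}
Let $A=\mathcal F\,\hat\o\,\mathcal B$, with $(\mathcal F,Q_{\mathcal F})$ contractible and $\mathcal B$ flat and complete over $\C[t]$.
Let $Q\in A$ be an odd element with $[Q,Q]=0$ in $A/\partial A$, which is congruent modulo $t$ to $Q_{\mathcal F}+Q_0$ with $Q_0\in\mathcal B$.
Then a convergent product of automorphisms $\exp(t^m\eta_{(0)})$, $m\ge1$, takes $Q$ to $Q_{\mathcal F}+Q_{\mathcal B}$ modulo $\partial A$.
Here $Q_{\mathcal B}\in\mathcal B$ is congruent to $Q_0$ modulo $t$, and $[Q_{\mathcal B},Q_{\mathcal B}]=0$ in $\mathcal B/\partial\mathcal B$.
\end{lem}

\begin{proof}
As a complex with an action of $\partial$, we have $\mathcal F=\operatorname{Sym}(\C[\partial]U)=\C\oplus\mathcal F_+$. A contraction of $U$ gives a
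contraction of $\mathcal F_+$ that commutes with $\partial$. It anticommutes with the zero mode of $Q_0$. So the differential
$\mathbf d_0=(Q_{\mathcal F}+Q_0)_{(0)}$ is acyclic on the quotient of $\mathcal F_+\o\mathcal B/t$ by the image of $\partial$.

Suppose that $Q\equiv Q_{\mathcal F}+Q_{\mathcal B}+t^mE$ modulo $t^{m+1}$ and $\partial A$, with $E\in\mathcal F_+\o\mathcal B$. Take the
$\mathcal F_+$-component of the equation $[Q,Q]=0$. Since $\partial$ is injective on $\mathcal F_+\o\mathcal B/t$, we may divide by $t^m$, and we get
$\mathbf d_0E\equiv0$ modulo $t$ and $\partial A$. Hence $E\equiv\mathbf d_0\eta$ for some $\eta$, and $\exp(t^m\eta_{(0)})$ removes $E$.
The last assertion is the $\C$-component of $[Q,Q]=0$.
\end{proof}

\begin{thm}
A BRST charge exists for every $\g$ and $\ka$.
\end{thm}

\begin{proof}
We first identify $\mathcal C$. The Drinfeld--Sokolov charge has degree $1$, and its symbol is $\sum u_xc^x$, summed over a basis of
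$\n=\g_{>0}$. Since $\n$ is Lagrangian in $\s$, this symbol makes $\mathcal D\o\mathcal G(\n)$ contractible, where $\mathcal G(\n)$ is the ghost
system of $\n$. Apply Lemma \ref{lem:splitting} with $\mathcal B=\mathcal C$. The element $Q_{\mathcal B}$ vanishes, because it has ghost number $1$.
So the cohomology of the completed Drinfeld--Sokolov complex is $\mathcal C$.

By \cite[Theorem 4.1]{KW}, $\W$ is a subalgebra of cocycles of the Drinfeld--Sokolov complex. Each generator $w_i$ is a ghost-corrected current attached to
an element of $\g^f$, plus terms of the same weight with derivatives or several such currents. Thus $w_i$ has degree $2d_i-1$ and symbol $u_i$.
We get a homomorphism from the Rees algebra of $\W$ to $\mathcal C$ which is bijective modulo $t$. The weight spaces have finite rank, so it is an isomorphism.

Next consider the affine BRST charge in $V\o\bar V\o\mathcal G(\g)$. Its bracket with itself vanishes because $k+\bar k=-2h^\vee$.
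It has degree $1$, and its symbol is $\sum(u_x+\bar u_x)c^x$, summed over a basis of $\g=\s\oplus\g^f$. The elements $u_x+\bar u_x$, $x\in\s$, span a
Lagrangian subspace of the generators of $\mathcal D\o\bar{\mathcal D}$. So the terms with $x\in\s$ make
$\mathcal F=\mathcal D\o\bar{\mathcal D}\o\mathcal G(\s)$ contractible. The complementary factor
$\mathcal B=\mathcal C\o\bar{\mathcal C}\o\mathcal G(\g^f)$ is the Rees algebra of $\mathbb B$. It needs no completion, since the weight spaces of
$\mathbb B$ are finite-dimensional. Lemma \ref{lem:splitting} gives an element $Q_{\mathcal B}$. Its value $Q$ at $t=1$ satisfies (Q1) and (Q2).

To prove (Q3) we pass to Zhu algebras modulo each power of $t$. The automorphisms of Lemma \ref{lem:splitting} become inner, since the elements $\eta$
have weight $1$. So they fix central elements. The Zhu algebra of $\mathcal D$ is a Weyl algebra. Hence any $z\in Z$, multiplied by a power of $t$,
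lies in the Zhu algebra of $\mathcal C$. As it is fixed by the automorphism of the first step, it is there the image of $z$ under the identification of Section 1.1.

The Zhu algebra of $V\o\bar V\o\mathcal G(\g)$ is $U(\g)\o U(\g)\o Cl(\g)$. The affine charge becomes the Chevalley--Eilenberg differential for the diagonal
action, up to a term linear in the $c^x$. That term is a character of $\g$, because both differentials square to zero, and so it vanishes.
We thus have the endomorphism complex of the standard free resolution of the bimodule $U(\g)$, and $z\o1-1\o z^\top$ is a coboundary in it.
This element is fixed by the automorphism of the second step. As a complex, the Zhu algebra of $\mathcal F$ is $\operatorname{Sym}U$, which retracts onto $\C$.
Therefore a power of $t$ times $z\o1-1\o z^\top$ is a coboundary in the Zhu algebra of $\mathcal B$. Setting $t=1$ gives (Q3).
\end{proof}

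\section{Tilting modules and the comparison with affine Lie algebras.}

\subsection{The category $\cO$ at opposite levels.}
Let $\Delta(\nu)$, $\nabla(\nu)$, $L(\nu)$ be the Verma, dual Verma and simple $\ghat$-modules of level $k$ with highest weight $\nu-\rho$.
For a real root $\beta=\alpha+n\delta$ we put
$$\<\nu,\beta^\vee\>=\<\nu,\alpha^\vee\>\pm n\ka_\alpha,\qquad \ka_\alpha=2\ka/(\alpha,\alpha),$$
with the upper sign at level $k$ and the lower sign at level $\bar k$. The root $\beta$ is \emph{integral} if this number is an integer.
The orbit of $\nu$ under the reflections in the integral roots is its linkage class $[\nu]\subset\nu+\mathbf Q$. It is the same set at both levels,
and $[-\nu]=-[\nu]$, $[w\nu]=w[\nu]$ for $w\in W$.

We call $\nu$ \emph{nondegenerate} if $\<\nu,\alpha^\vee\>\notin\Z$ for all $\alpha\in\Phi$. This depends only on $[\nu]$.
The group of $w\in W$ with $w\nu-\nu\in\mathbf Q$ is generated by the reflections in the integral roots of $\Phi$. Hence, for nondegenerate $\nu$,
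\begin{equation}\label{eq:free}
w\in W\ \text{ and }\ w\nu\in[\nu]\quad\Longrightarrow\quad w=1.
\end{equation}

Let $\cO[\lambda]$ be the block of the category $\cO$ at level $k$ attached to $[\lambda]$. At level $\bar k$ we need the deformed block $\OS[\mu]$ \cite{Fi}.
Its objects are finitely generated graded $\ghat\o S$-modules, on whose weight space of weight $\nu$ an element $h\in\h$ acts by $(\nu+\xi)(h)$.
The objects killed by $\m$ are the modules of finite length in the usual block.

At the negative level only finitely many weights of a class lie below a given one. The subcategory attached to a finite lower set of weights is a
highest weight category over $S$, with standard and costandard objects $\bar\Delta_S(\nu)$ and $\bar\nabla_S(\nu)$. We use the following standard
consequences; see \cite{Fi} and \cite[\S4]{R}.
\begin{enumerate}
\item Each such subcategory has enough projectives, and they have $\bar\Delta_S$-flags.
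\item The indecomposable tilting module $T(\nu)$ has a unique $S$-flat lift $T_S(\nu)$. It has both a $\bar\Delta_S$-flag and a $\bar\nabla_S$-flag,
with the same multiplicities.
\item Every object $N$ is isomorphic, in the bounded derived category, to a unique minimal bounded complex of sums of the $T_S(\nu)$.
Here minimal means that no component of the differential is an isomorphism.
\end{enumerate}
We write $m^i_\nu(N)$ for the multiplicity of $T_S(\nu)$ in degree $i$ of the minimal complex. We also need Soergel's formula \cite[Theorem 5.1]{So},
which in our notation reads
\begin{equation}\label{eq:Soergel}
\bigl(T(\mu):\bar\Delta(-\nu)\bigr)=\bigl[\Delta(\nu):L(-\mu)\bigr].
\end{equation}

\begin{lem}\label{lem:count}
Let $C$ be an exact functor from $\OS[\mu]$ to complexes of vector spaces. Suppose that $C(T_S(\nu))$ is acyclic for $\nu\ne\mu$, and that the
cohomology of $C(T_S(\mu))$ is one-dimensional and lies in degree $a$. Then $\dim H^{a+i}C(N)=m^i_\mu(N)$ for all $N$ and $i$, and $\m$ acts on this space by zero.
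\end{lem}

\begin{proof}
Apply $C$ to the minimal complex $T^\bullet$ of $N$. The spectral sequence gives $H^{a+i}C(N)=H^i\bigl(H^aC(T^\bullet)\bigr)$.
The ring $\operatorname{End}T_S(\mu)$ is local, so its maximal ideal acts by zero on the line $H^aC(T_S(\mu))$.
By minimality, the differential of $H^aC(T^\bullet)$ vanishes.
\end{proof}

\subsection{The quantum Drinfeld--Sokolov reduction.}
The ``minus'' reduction $H_-M$ of \cite{FKW} is the Drinfeld--Sokolov cohomology of the module obtained by twisting $M$ by the longest element
$w_0\in W$ and by the spectral flow along $\rho^\vee$. The following results of Arakawa \cite[\S7]{A2} hold at both levels.

\begin{prop}\label{prop:Arakawa}
On the category $\cO$ this cohomology is concentrated in one degree, and defines an exact functor $H_-$. It preserves the grading up to a constant shift.
The top of $H_-M$ is the space of Whittaker coinvariants of the top of $M$, with the induced action of $Z$.
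We have $H_-\Delta(\nu)=\bM(\nu)$, and $H_-L(\nu)$ is $\bL(\nu)$ or zero. If $\nu$ is nondegenerate, then $H_-L(\nu)=\bL(\nu)$ and $H_-\nabla(\nu)=\bM^\vee(\nu)$.
\end{prop}

By the long exact sequence, $H_-$ is exact on the objects of finite length of $\OS[\mu]$. For a general object we put
$H_-N=\varprojlim H_-(N/\m^nN)$, the limit being taken in each degree. By the Artin--Rees lemma this is an exact $S$-linear functor, so it takes
$S$-flat objects to families. For nondegenerate $\nu$ it takes $\bar\Delta_S(\nu)$ to $\bar\bM_S(\nu)$, and $\bar\nabla_S(\nu)$ to $\bar\bM_S^\vee(\nu)$.

\begin{prop}\label{prop:onto}
Let $\mu$ be nondegenerate. Every $\Wb$-module of finite length whose composition factors have highest weights in $[\mu]$ is isomorphic to $H_-N$
for some $N\in\OS[\mu]$.
\end{prop}

\begin{proof}
Fix a finite lower set in $[\mu]$ containing these highest weights. We use only modules with composition factors from this set.
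For an object $A$ of $\OS[\mu]$ and a $\Wb$-module $B$ of finite length, put
$$E^i(A,B)=\varinjlim_n\Ext^i_{\Wb}\bigl(H_-(A/\m^nA),B\bigr),\qquad i=0,1.$$
There are six-term exact sequences in both variables.

First let $A=\bar\Delta_S(\nu)$ and $B=\bar\bM^\vee(\nu')$. The module $H_-(A/\m^nA)$ is induced from $Z/(\ker\chi_\nu)^n$, and the only singular vectors
of $B$ are those of its top. By \eqref{eq:free}, $\dim E^0(A,B)=\delta_{\nu\nu'}$. We claim that $E^1(A,B)=0$. Consider an extension of $H_-(A/\m^nA)$ by $B$.
If $B$ has no vectors of lower degree than the generator of $H_-(A/\m^nA)$, then this generator lifts to a singular vector killed by a power of $\ker\chi_\nu$.
The extension then splits after increasing $n$. Otherwise the top of the extension is the top of $B$, and the universal property of the dual Verma module
gives a retraction onto $B$.

Now let $P$ be projective. We claim that for every object $N$ of finite length
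\begin{equation}\label{eq:proj}
\Hom(P,N)\cong E^0(P,H_-N),\qquad E^1(P,H_-N)=0.
\end{equation}
The map in the first statement is injective, since $H_-$ is exact and kills no simple module of the block. If $N$ has a finite filtration by dual Verma modules,
both statements follow from the previous paragraph by counting dimensions. Any $N$ embeds into such a module $I$, namely the dual of some $P'/\m^nP'$ with
$P'$ projective. Embedding $I/N$ in the same way, we get the first statement by left exactness. It shows that $E^0(P,H_-I)\to E^0(P,H_-(I/N))$ is onto,
and this gives the second statement.

By \eqref{eq:proj}, applied to simple modules, $E^0(P,\cdot)$ is exact on all $\Wb$-modules of finite length. So any such module has a presentation
$H_-(P_1/\m^{n_1}P_1)\to H_-(P_0/\m^{n_0'}P_0)$ with $P_0,P_1$ projective. By \eqref{eq:proj}, this map comes from a map of $\ghat$-modules,
and we take for $N$ its cokernel.
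\end{proof}

\subsection{Semi-infinite cohomology of tilting modules.}
We write $\Hs{\bullet}(\ghat;M\o N)$ for the cohomology of the affine BRST complex $M\o N\o\mathcal G(\g)$. As in \cite{FS}, it is relative only to the center,
and the vacuum has ghost number zero.

\begin{prop}\label{prop:tilting}
For $M\in\cO[\lambda]$ and $N\in\OS[-\lambda]$, let $C(M,N)$ be either the affine BRST complex of $M\o N$ or, if $\lambda$ is nondegenerate, the BRST
complex of $H_-M\o H_-N$. In both cases
$$\dim H^{n_0+i}\,C(L(\lambda),N)=m^i_{-\lambda}(N),$$
and $\m$ acts on the cohomology by zero.
\end{prop}

\begin{proof}
Both complexes are exact functors of $M$ and $N$. For $\nu\in[\lambda]$ and $\mu\in[-\lambda]$ we have
\begin{equation}\label{eq:delta}
H^iC(\Delta(\nu),\bar\nabla_S(\mu))\cong H^iC(\nabla(\nu),\bar\Delta_S(\mu))\cong
\begin{cases}\C,&\mu=-\nu\text{ and }i=n_0,\\0,&\text{otherwise.}\end{cases}
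\end{equation}
For the $\W$-algebra this follows from Proposition \ref{prop:reduction} and \eqref{eq:free}. For $\ghat$, the argument of Proposition \ref{prop:reduction} with
the PBW filtration reduces the complex to its extreme weight, as in \cite{FGZ}. There it is the cochain complex of $\h$ acting on $S$ through $\nu+\mu+\xi$,
shifted by $n_+$, and \eqref{eq:delta} follows.

Let $T=T_S(\mu)$. By \eqref{eq:delta} and the two flags of $T$, the complexes $C(\Delta(\nu),T)$ and $C(\nabla(\nu),T)$ have cohomology only in degree $n_0$.
We claim that the same holds for $C(M,T)$, for every $M$ in the block.

The complex is graded by conformal weight, so fix one graded piece. The module $M$ has a finite filtration whose quotients either are simple, or begin in such
a high degree that they do not contribute to this piece. Moreover, only finitely many $L(\nu)$ contribute. So it suffices to treat these $L(\nu)$, and we do so by
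induction on the highest weight order. For $i>n_0$, the space $H^iC(L(\nu),T)$ embeds into $H^{i+1}C(K,T)$, where $K$ is the maximal submodule of $\Delta(\nu)$.
For $i<n_0$, it is a quotient of $H^{i-1}C(\nabla(\nu)/L(\nu),T)$. Both spaces vanish by induction, which proves the claim.

Consequently $M\mapsto H^{n_0}C(M,T)$ is exact. Put $a_\nu=\dim H^{n_0}C(L(\nu),T)$. By \eqref{eq:delta} and \eqref{eq:Soergel},
$$\sum_{\nu'}[\Delta(\nu):L(\nu')]\,a_{\nu'}=\bigl(T(\mu):\bar\Delta(-\nu)\bigr)=[\Delta(\nu):L(-\mu)].$$
The middle term is finite and vanishes for almost all $\nu$, so the same is true of $a_\nu$. The system is unitriangular, hence $a_\nu=\delta_{\nu,-\mu}$.
It remains to apply Lemma \ref{lem:count}.
\end{proof}

\begin{thm}\label{thm:comparison}
Let $\lambda$ be nondegenerate.
\begin{enumerate}
\item For every $N\in\OS[-\lambda]$ and every $i$ there is an isomorphism of finite-dimensional spaces
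$$\Hs{i}\bigl(\W;\bL(\lambda)\o H_-N\bigr)\cong\Hs{i}\bigl(\ghat;L(\lambda)\o N\bigr).$$
\item If a $\Wb$-module $N$ of finite length has no composition factor with highest weight in $-W[\lambda]$, then $\Hs{\bullet}(\W;\bL(\lambda)\o N)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
The first statement is immediate from Proposition \ref{prop:tilting}. For the second we may assume that $N=\bar\bL(\mu)$. By Proposition \ref{prop:Arakawa},
the module $\bar\bM(\mu)$ has finite length, and its other composition factors have highest weights in $[\mu]$ and larger conformal weight.
Only finitely many such weights exist. So by induction we may assume that $N=\bar\bM(\mu)$, with $-\mu\notin W[\lambda]$.
By Proposition \ref{prop:reduction}, this module has no cohomology with any $\bM^\vee(\nu)$, $\nu\in[\lambda]$.
The induction in the previous proof then shows that it has none with any $\bL(\nu)$, $\nu\in[\lambda]$.
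\end{proof}

\section{Minimal models coupled to $\W$-gravity.}

\subsection{Twisted Verma modules.}
We call $\lambda$ \emph{dominant} if $\<\lambda,\beta^\vee\>\notin\Z_{\le0}$ at level $k$, for all positive real roots $\beta$. This includes regularity.
We call $\lambda$ \emph{minimal} if it is dominant and nondegenerate, that is, if
\begin{equation}\label{eq:minimal}
\<\lambda,\alpha^\vee\>+n\ka_\alpha\notin\Z_{\le0}\qquad\text{for all }\alpha\in\Phi,\ n\ge0.
\end{equation}
This condition is invariant under $W$ and under $\lambda\mapsto-\lambda$. The modules of the minimal series of \cite{FKW} have minimal highest weights.

Let $R(\mu)$ be the finite set of positive real roots $\beta$ with $\<\mu,\beta^\vee\>\in\Z_{>0}$ at level $\bar k$. Split it as $R^+(\mu)\sqcup R^-(\mu)$,
according to the sign of $\alpha$ in $\beta=\alpha+n\delta$, and put
\begin{equation}\label{eq:g}
g(\mu)=n_+-|R^+(\mu)|+|R^-(\mu)|.
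\end{equation}
For nondegenerate $\mu$, the elements of $R(\mu)$ correspond to the solutions of $\<\mu,\alpha^\vee\>=m+n\ka_\alpha$ with $\alpha\in\Phi$ and integers $m,n\ge1$.
These are the vanishing factors of the Kac determinant. In this case $R^\pm(-\mu)$ has the same size as $R^\mp(\mu)$.

We say that a graded space is an \emph{exterior algebra beginning in degree $a$} if its component of degree $a+i$ is isomorphic to $\bigwedge^i\C^r$ for all $i$.
No product is implied.

Let $s$ be a simple reflection of the affine Weyl group $\hat W$, with simple root $\beta_s$ and negative Chevalley generator $f_s$.
If $f_s$ acts injectively on $N$, then $T_sN$ is the module $N[f_s^{-1}]/N$, twisted by the automorphism of $\ghat$ lifting $s$.
For $y\in\hat W$ with reduced expression $s_1\cdots s_n$, the twisted Verma module is
$$\bar\Delta^y(\nu)=T_{s_1}\cdots T_{s_n}\bar\Delta(y^{-1}\nu).$$
Let $I(y)$ be the set of positive roots that $y^{-1}$ makes negative. We use the following facts from \cite{A1,A3}; the description of Wakimoto modules in (T3) is due to Arkhipov.
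\begin{enumerate}
\item[(T1)] At each step in the definition of $\bar\Delta^y(\nu)$ the element $f_{s_i}$ acts injectively.
We have $T_s\bar\Delta(\nu)\cong\bar\Delta(s\nu)$ unless $\<\nu,\beta_s^\vee\>\in\Z_{<0}$.
\item[(T2)] If $\beta_s$ is not integral for $\nu$, then $f_s$ is injective on the block of $\nu$, and $T_s$ is an equivalence from this block to the block of $s\nu$.
\item[(T3)] If $I(ys)=I(y)\sqcup\{\beta\}$, there is a canonical map $\bar\Delta^y(\nu)\to\bar\Delta^{ys}(\nu)$, which is an isomorphism unless $\beta\in R(\nu)$.
The Wakimoto module $\mathbb W(\nu)$ with highest weight $\nu-\rho$ is the direct limit of the $\bar\Delta^y(\nu)$ along a chain of translations $y$ whose sets
$I(y)$ exhaust $\{\alpha+n\delta:\alpha\in\Phi_+,\ n\ge0\}$.
\end{enumerate}
Since $R(\nu)$ is finite, the limit in (T3) stabilizes. So $\mathbb W(\nu)\cong\bar\Delta^y(\nu)$ for some $y$ with $I(y)\cap R(\nu)=R^+(\nu)$,
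and $\mathbb W(\nu)\cong\bar\Delta(\nu)$ if $R^+(\nu)$ is empty.

\begin{lem}\label{lem:step}
Let $N$ be a module of finite length in the block $[-\lambda]$ at level $\bar k$, on which $f_s$ acts injectively.
\begin{enumerate}
\item If $\<\lambda,\beta_s^\vee\>\in\Z_{>0}$, then $\Hs{i}(\ghat;L(\lambda)\o T_sN)\cong\Hs{i+1}(\ghat;L(\lambda)\o N)$.
\item If $\<\lambda,\beta_s^\vee\>\notin\Z$, then $\Hs{i}(\ghat;L(s\lambda)\o T_sN)\cong\Hs{i}(\ghat;L(\lambda)\o N)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The module $N[f_s^{-1}]$ is smooth, so the BRST complex of $L(\lambda)\o N[f_s^{-1}]$ is defined. The element $f_s$ acts on it as a sum of three commuting operators.
The one on $N[f_s^{-1}]$ is invertible, and those on $L(\lambda)$ and on the ghosts are locally nilpotent. So $f_s$ acts invertibly. It is also homotopic to zero,
hence the complex is acyclic. The long exact sequence gives the statement with $N[f_s^{-1}]/N$ in place of $T_sN$.
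Both $L(\lambda)$ and the ghost system are integrable for the $\mathfrak{sl}_2$ attached to $s$, and the lift of $s$ preserves the ghost number.
So twisting by $s$ does not change the cohomology.

(2) The formula for $T_s$ defines an exact functor on $\OS[-\lambda]$, which commutes with reduction modulo $\m$. By (T1) and (T2) it takes $T(\mu)$ to $T(s\mu)$.
So it takes $T_S(\mu)$ to a flat lift of $T(s\mu)$, which is $T_S(s\mu)$. By Proposition \ref{prop:tilting}, the functor $N\mapsto C(L(s\lambda),T_sN)$ satisfies
the hypotheses of Lemma \ref{lem:count} with $\mu=-\lambda$ and $a=n_0$. Both sides therefore have dimension $m^{i-n_0}_{-\lambda}(N)$.
\end{proof}

\begin{prop}\label{prop:twisted}
Let $\lambda$ be dominant, $\nu\in[-\lambda]$ and $y\in\hat W$. Then $\Hs{\bullet}(\ghat;L(\lambda)\o\bar\Delta^y(\nu))$ is an exterior algebra beginning in degree
$$n_++|R(\nu)\setminus I(y)|-|R(\nu)\cap I(y)|.$$
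\end{prop}

\begin{proof}
We first take $y=1$. If $R(\nu)$ is empty, then $\nu=-\lambda$ and $\bar\Delta_S(\nu)=T_S(\nu)$. By Proposition \ref{prop:tilting} the deformed complex has cohomology
$S/\m$ in degree $n_0$. Reducing modulo $\m$, we get $\operatorname{Tor}^S(\C,\C)$, which is an exterior algebra beginning in degree $n_+$.

Otherwise let $\beta\in R(\nu)$ have minimal height, and choose $s$ with $\<\beta,\beta_s^\vee\>>0$. If $\beta=\beta_s$, then $T_s\bar\Delta(\nu)=\bar\Delta(s\nu)$ and
$|R(s\nu)|=|R(\nu)|-1$, and Lemma \ref{lem:step}(1) applies. Suppose that $\beta\ne\beta_s$. Then $s\beta$ is a positive root of smaller height.
The number $\<\nu,\beta_s^\vee\>$ is not zero, by regularity. It is not a positive integer, by the choice of $\beta$. It is not a negative integer, since
then $s\beta$ would lie in $R(\nu)$. So $\beta_s$ is not integral, $s\lambda$ is dominant, $R(s\nu)=sR(\nu)$, and Lemma \ref{lem:step}(2) applies.
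Induction on $|R(\nu)|$, and then on the height of $\beta$, settles the case $y=1$.

For general $y$ we start from $\bar\Delta(y^{-1}\nu)$ and apply the twisting functors one at a time. By Lemma \ref{lem:step}, each integral step lowers the degree by one,
and the other steps preserve it. The number of integral steps is the number of integral roots in $I(y)$. This is $|R(\nu)\cap I(y)|+l$, where $l$ counts the roots
$\beta\in I(y)$ with $\<\nu,\beta^\vee\>\in\Z_{<0}$. On the other hand, $|R(y^{-1}\nu)|=|R(\nu)\setminus I(y)|+l$. The formula follows.
\end{proof}

\subsection{Fock modules.}
The Wakimoto realization maps $\bar V$ to the tensor product of a $\beta\gamma$-system $\mathcal D'$ and a Heisenberg algebra $\bar\pi$.
The currents of $\n$ go into $\mathcal D'$, and $H_{DS}(\mathcal D')=\C$. The induced map $\Wb\to\bar\pi$ is the Miura map \cite{ACL}.
We write $F_\mu$ for the Fock module of $\bar\pi$ with highest weight $\mu-\rho-\ka\rho^\vee$. The Zhu algebra of $\Wb$ acts on its top by $\chi_\mu$,
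and its contragredient is $F_{-\mu}$. Replacing $\mu$ by $\mu+\xi$ gives a family $F_{\mu,S}$.

For a $\ghat$-module $M$ in the category $\cO$, let $M^\dagger$ be its contragredient, twisted by $w_0$. This is a duality of $\cO$ which takes $L(\nu)$ to $L(-w_0\nu)$
and $\Delta(\nu)$ to $\nabla(-w_0\nu)$. Poincar\'e duality for the BRST complex \cite{FGZ} gives
\begin{equation}\label{eq:PD}
\Hs{i}(\ghat;M^\dagger\o N^\dagger)\cong\Hs{\dim\g-i}(\ghat;M\o N)^*.
\end{equation}

\begin{lem}\label{lem:Fock}
We have $F_\mu\cong H_-(\mathbb W(-\mu)^\dagger)$, and $F_{\mu,S}$ is the reduction of an object of $\OS[w_0\mu]$. Suppose that $\mu$ is nondegenerate.
Then $F_\mu\cong\bar\bM^\vee(\mu)$ if $R^-(\mu)$ is empty, and $F_\mu\cong\bar\bM(\mu)$ if $R^+(\mu)$ is empty.
\end{lem}

\begin{proof}
In $H_-(\mathbb W(\nu)^\dagger)$ the two twists by $w_0$ cancel. What remains is the contragredient of $\mathbb W(\nu)$, twisted by a spectral flow.
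The Sugawara vector and the Cartan currents are sums of fields of $\mathcal D'$ and of $\bar\pi$, so both operations can be performed on the two tensor factors separately.
We get $H_{DS}(P)\o F_{-\nu+\nu_0}$, where the $\mathcal D'$-module $P$ and the vector $\nu_0$ do not depend on $\nu$.

The module $\mathbb W(\nu)^\dagger$ has the character of $\bar\Delta(-w_0\nu)$. By exactness, its reduction has the character of a Fock module, so $H_{DS}(P)$ is one-dimensional.
The top of the reduction has the character $\chi_{-\nu}$ for every $\nu$, so $\nu_0=0$. The same argument applies with $\nu-\xi$ in place of $\nu$.

If $R^-(\mu)$ is empty, then so is $R^+(-\mu)$. Hence $\mathbb W(-\mu)$ is a Verma module, and $F_\mu$ is a dual Verma module by Proposition \ref{prop:Arakawa}.
The last statement follows by taking contragredients.
\end{proof}

\begin{thm}\label{thm:LZ}
Let $\lambda$ be a minimal weight and $\mu\in\h^*$. If $-\mu\notin W[\lambda]$, then $\Hs{\bullet}(\W;\bL(\lambda)\o F_\mu)=0$. If $-\mu\in W[\lambda]$, then
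$$\Hs{g(\mu)+i}\bigl(\W;\bL(\lambda)\o F_\mu\bigr)\cong\textstyle\bigwedge^i\C^r\qquad\text{for all }i\in\Z,$$
and $\Hs{\bullet}(\W;\bL(\lambda)\o F_{\mu,S})$ is one-dimensional and lies in ghost number $g(\mu)+r$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:Fock}, $F_\mu$ has finite length, and its composition factors have highest weights in $W[\mu]$. So the vanishing follows from Theorem \ref{thm:comparison}(2).

In the other case we replace $\lambda$ by a $W$-conjugate, so that $-\mu\in[\lambda]$. The weight $-\lambda$ is dominant, and $L(-\lambda)^\dagger=L(w_0\lambda)$ reduces to $\bL(\lambda)$.
By Theorem \ref{thm:comparison}(1), Lemma \ref{lem:Fock} and \eqref{eq:PD},
$$\Hs{i}\bigl(\W;\bL(\lambda)\o F_\mu\bigr)\cong\Hs{\dim\g-i}\bigl(\ghat;L(-\lambda)\o\mathbb W(-\mu)\bigr)^*.$$
By (T3) and Proposition \ref{prop:twisted}, the affine cohomology of $L(-\lambda)\o\mathbb W(-\mu)$ is an exterior algebra beginning in degree
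$$n_++|R^-(-\mu)|-|R^+(-\mu)|=2n_+-g(\mu).$$
Since $\dim\g=2n_++r$, the left side is an exterior algebra beginning in degree $g(\mu)$.

By Lemma \ref{lem:Fock} and Proposition \ref{prop:tilting}, the cohomology for $F_{\mu,S}$ is finite-dimensional and killed by $\m$. Let $a\le b$ be the extreme degrees in which it is nonzero.
The complex for $F_\mu$ is obtained from this complex of free $S$-modules by reduction modulo $\m$. So its extreme nonzero degrees are $a-r$ and $b$, and in degree $b$ the two
complexes have the same cohomology. Hence $a=b=g(\mu)+r$, and the dimension is one.
\end{proof}

\begin{example}\label{ex:ADE}
Let $\g$ be simply-laced with Coxeter number $h$, and let $\ka=p/q$ with coprime $p,q\ge h$. The minimal series consists of the modules with highest weights
$$\lambda=(\lambda_1+\rho)-\ka(\lambda_2+\rho),\qquad\lambda_1\in\mathbf P_+^{p-h},\quad\lambda_2\in\mathbf P_+^{q-h},$$
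where $\mathbf P^l_+$ is the set of dominant integral weights of level at most $l$. The cohomology is nonzero exactly for
\begin{equation}\label{eq:momenta}
\mu=-w_1(\lambda_1+\rho)+p\gamma+\ka\,w_2(\lambda_2+\rho),\qquad w_1,w_2\in W,\quad\gamma\in\mathbf Q.
\end{equation}
Write $\mu=a+\ka b$ with integral weights $a,b$. The representations of $(\mu,\alpha)$ in the form $m+n\ka$ are given by $m=(a,\alpha)-jp$, $n=(b,\alpha)+jq$ with $j\in\Z$.
Counting those with $m,n\ge1$ and those with $m,n\le-1$ turns \eqref{eq:g} into \eqref{eq:i3}. For $\g=\mathfrak{sl}_2$ we recover the theorem of \cite{LZ}.
\end{example}

\section{Levi subalgebras and critical $\W$-strings.}

\subsection{An analogue of Kostant's theorem.}
Let $\lev\supset\h$ be a standard Levi subalgebra, with roots $\Phi_\lev$ and Weyl group $W_\lev$. We equip it with the invariant form of $\g$.
Its $\W$-algebra is the tensor product of the $\W$-algebras of the simple factors and of the Heisenberg algebra of the center. We take the sum of BRST charges of the factors,
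using $\sum c^i(w_i+\bar w_i)$ for the center. Everything in Sections 1--3 then applies to $\lev$, and we mark the corresponding objects by a subscript.

The Miura map factors as $\Wb(\g)\to\Wb(\lev)\to\bar\pi$ \cite{G}. The labels of a given Fock module for $\g$ and for $\lev$ differ by a fixed vector in the center of $\lev$.
For a $\Wb(\lev)$-module $N$, we define $\Res N$ by shifting the zero modes of the center by this vector and then restricting to $\Wb(\g)$.
Thus $\Res F_{\mu,\lev}=F_\mu$.

Let $\lambda$ be a minimal weight for $\g$. The set $W[\lambda]$ is stable under $W_\lev$ and is a union of linkage classes for $\lev$. Each of these classes contains exactly one weight
that is minimal for $\lev$. Let $\Sigma_\lev(\lambda)$ be the set of these weights, taken modulo $W_\lev$. For $\lambda'\in\Sigma_\lev(\lambda)$ put
$$\sigma(\lambda')=g(-\lambda')-|\Phi_\lev\cap\Phi_+|.$$

\begin{thm}\label{thm:Levi}
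For every $\Wb(\lev)$-module $N$ in the category $\cO$ and every $i$,
$$\Hs{i}\bigl(\W(\g);\bL(\lambda)\o\Res N\bigr)\cong
\bigoplus_{\lambda'\in\Sigma_\lev(\lambda)}\Hs{i-\sigma(\lambda')}\bigl(\W(\lev);\bL_\lev(\lambda')\o N\bigr).$$
\end{thm}

\begin{proof}
By the linkage principle \cite{D}, $N$ is a direct sum of modules, each of which has all its highest weights in one set $W_\lev[\mu]_\lev$. So we may assume that $N$ is one such summand.
It has finite length, because only finitely many weights of the class have conformal weight above a given bound.

Suppose first that $-\mu\notin W[\lambda]$. The composition factors of $N$ are subquotients of modules $F_{\nu,\lev}$ with $\nu\in[\mu]_\lev$.
So those of $\Res N$ have highest weights in $W[\mu]$, and both sides vanish by Theorem \ref{thm:comparison}(2).

Otherwise we may take $\mu=-\lambda'$ with $\lambda'\in\Sigma_\lev(\lambda)$. By Theorem \ref{thm:comparison}(2), only this $\lambda'$ contributes to the right side.
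We first check that
\begin{equation}\label{eq:const}
g(\nu)-g_\lev(\nu)=\sigma(\lambda')\qquad\text{for all }\nu\in W_\lev[-\lambda']_\lev .
\end{equation}
This holds for $\nu=-\lambda'$, where $R_\lev(\nu)$ is empty. The left side is invariant under $W_\lev$, which permutes $\Phi_+\setminus\Phi_\lev$.
For sets $A,B$ with finite symmetric difference put $\ind(A,B)=|A\setminus B|-|B\setminus A|$. Let $U$ be the set of integral real roots $\alpha+n\delta$ with
$\alpha\in\Phi_+\setminus\Phi_\lev$ and $n\in\Z$. Let $U_+\subset U$ consist of the positive roots, and $U_\nu\subset U$ of the roots $\beta$ with $\<\nu,\beta^\vee\><0$.
Since $\nu$ is regular,
$$g(\nu)-g_\lev(\nu)=|\Phi_+\setminus\Phi_\lev|+\ind(U_\nu,U_+).$$
A reflection $s$ in an integral real root of $\lev$ preserves $U$, and $U_{s\nu}=sU_\nu$. Hence
$$\ind(U_{s\nu},U_+)=\ind(U_\nu,sU_+)=\ind(U_\nu,U_+)+\ind(U_+,sU_+).$$
The last term is unchanged when $s$ is applied to both arguments, and this exchanges them. So it vanishes, and \eqref{eq:const} follows.

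Now consider two exact functors on the deformed block $[-\lambda']_\lev$ of the affine Lie algebra of $\lev$. Let $C_1(A)$ be the BRST complex of $\bL(\lambda)\o\Res H_-A$ for $\W(\g)$,
and let $C_2(A)$ be the BRST complex of $\bL_\lev(\lambda')\o H_-A$ for $\W(\lev)$. Put
$$a_2=|\Phi_\lev\cap\Phi_+|+r,\qquad a_1=a_2+\sigma(\lambda'),\qquad \ell(\nu)=|R_\lev(\nu)|.$$

Let $\nu\in[-\lambda']_\lev$. Choose $w\in W_\lev$ such that the real part of $w\nu$ is antidominant for $\lev$. Then $R^+_\lev(w\nu)$ is empty.
By Lemma \ref{lem:Fock} and Section 1.1, $H_-\bar\Delta_S(\nu)$ is the Fock family with momentum $w(\nu+\xi)$. In the same way, $H_-\bar\nabla_S(\nu)$ is the Fock family
with momentum $w_{0,\lev}w(\nu+\xi)$. We apply Theorem \ref{thm:LZ} to $\g$ and to $\lev$, and use \eqref{eq:const}. For $j=1,2$ we find that
\begin{align*}
C_j(\bar\Delta_S(\nu))&\ \text{ has cohomology $\C$ in degree } a_j+\ell(\nu),\\
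C_j(\bar\nabla_S(\nu))&\ \text{ has cohomology $\C$ in degree } a_j-\ell(\nu).
\end{align*}

Let $T$ be a tilting object. Its $\bar\Delta_S$-flag places the cohomology of $C_j(T)$ in degrees $\ge a_j$, and its $\bar\nabla_S$-flag places it in degrees $\le a_j$.
So the cohomology lies in degree $a_j$, and its dimension is the Euler characteristic
$$\sum_\nu(-1)^{\ell(\nu)}\bigl(T:\bar\Delta_S(\nu)\bigr).$$
This number does not depend on $j$. By Proposition \ref{prop:tilting}, applied to $C_2$, it is $1$ for $T=T_S(-\lambda')$ and $0$ for the other indecomposable tilting objects.
Lemma \ref{lem:count} now gives
$$\dim H^{a_1+i}C_1(A)=m^i_{-\lambda'}(A)=\dim H^{a_2+i}C_2(A)$$
for all $A$. By Proposition \ref{prop:onto}, the module $N$ has the form $H_-A$. This proves the theorem.
\end{proof}

\subsection{Critical $\W$-strings.}
Let $\g$ be simply-laced of rank $r\ge2$, and take $\ka=h/(h+1)$ and $\lambda=\rho-\ka\rho$. Then $\bL(\lambda)$ is the minimal model of central charge zero,
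which is one-dimensional \cite{FKW,A2}. The BRST complex becomes $N\o\mathcal G$, with a single copy of the $\W$-algebra. This is the complex of the critical $\W$-string.
For $\g=\mathfrak{sl}_3$ the central charge of $N$ is $100$, as in \cite{TM}.

Let $\lev$ have a single positive root $\alpha$. Then $\Wb(\lev)$ is the tensor product of $r-1$ free bosons and the Virasoro algebra of central charge
$$13+6(\ka+\ka^{-1})=26-c_h,\qquad c_h=1-\frac6{h(h+1)}.$$
The modules $\Res(\mathcal M\o\pi_\nu)$, where $\mathcal M$ is a Virasoro module and $\pi_\nu$ is a Fock module of the $r-1$ bosons, include the realizations by many scalar
fields on which $\W$-string theory is built.

\begin{cor}\label{cor:critical}
Let $\mathcal M$ be any Virasoro module of central charge $26-c_h$ in the category $\cO$. Then
$$\Hs{i}\bigl(\W;\Res(\mathcal M\o\pi_\nu)\bigr)\cong\bigoplus_{\lambda'}\bigoplus_{j}
\Hs{i-j-\sigma(\lambda')}\bigl(\Vir;\mathbf V_{\lambda'}\o\mathcal M\bigr)\o\textstyle\bigwedge^j\C^{r-1},$$
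where $\lambda'$ runs over the finitely many elements of $\Sigma_\lev(\lambda)$ with central component $-\nu$, and $\mathbf V_{\lambda'}$ is the Virasoro factor of $\bL_\lev(\lambda')$.
Every $\mathbf V_{\lambda'}$ is a simple module of the unitary minimal model $(h,h+1)$, and every simple module of this model occurs for some $\nu$.

In particular, let $\mathcal M=\mathcal U\o\pi^{1,1}_P$, where $\mathcal U$ is unitary of central charge $24-c_h$, and $\pi_P^{1,1}$ is the Fock module of two-dimensional Minkowski space
with momentum $P\ne0$. Then each Virasoro cohomology above consists of two copies, in ghost numbers $1$ and $2$, of the subspace of weight $1-P^2/2$ in the unitary module
$\mathbf V_{\lambda'}\o\mathcal U$.
\end{cor}

\begin{proof}
The formula follows from Theorem \ref{thm:Levi} and the K\"unneth formula. Indeed, a pair of Fock modules for the center contributes $\bigwedge^\bullet\C^{r-1}$ if their momenta cancel, and nothing otherwise.

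Put $p=h$ and $q=h+1$. By \eqref{eq:momenta}, the number $n=q(\lambda',\alpha)$ is an integer. Condition \eqref{eq:minimal} for $\lev$ says that $|n|$ does not lie in
$p\Z_{\ge0}+q\Z_{\ge0}$. The nonnegative integers outside this semigroup are the numbers $|aq-bp|$ with $0<a<p$ and $0<b<q$. They are finite in number, and the corresponding conformal
weights $(n^2-1)/4pq$ are those of the minimal model.

Conversely, the weights $w_1\rho-\ka w_2\rho$ lie in $W[\lambda]$, and the roots of $\g$ take all heights from $1$ to $h-1$. So all labels $(a,b)$ with $b\le h-1$ occur.
The label $(a,h)$ gives the same module as $(h-a,1)$. The last statement is the no-ghost theorem for the bosonic string \cite{FGZ,LZ2}.
\end{proof}

For $\g=\mathfrak{sl}_N$ we have $h=N$, and this is the statement predicted in \cite{DDR,LPSX}. For $N=3$ the minimal model is the Ising model, and the effective intercepts are
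$1$, $15/16$ and $1/2$, in agreement with \cite{FW,LPWX}. Taking $\lev$ of type $\mathfrak{sl}_M$ in Theorem \ref{thm:Levi}, we express the spectrum of the critical $\W_N$-string through those of
non-critical $\W_M$-strings with $(N,N+1)$ minimal matter, as expected in \cite{BBPR}.

\section{Extensions and open questions.}

\subsection{The modified regular representation.}
The comparison theorem also explains the coincidence found in \cite{FS}, on the level of graded vector spaces and for every $\g$. Let $\ka$ be irrational.
For a dominant integral weight $\lambda$, let $\mathbf T_\lambda$ and $\bar{\mathbf T}_\lambda$ be the reductions $H_{DS}$ of the Weyl modules at the two levels, and put $\lambda^*=-w_0\lambda$.
The modified regular representation of the $\W$-algebra is $\bigoplus_\lambda\mathbf T_\lambda\o\bar{\mathbf T}_{\lambda^*}$.

\begin{cor}
For irrational $\ka>0$ we have $\Hs{\bullet}(\W;\mathbf T_\lambda\o\bar{\mathbf T}_{\lambda^*})\cong H^\bullet(\g;\C)$. Hence the cohomology of the modified regular representation is isomorphic,
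as a graded space, to the representation ring of $\g$ tensored with $H^\bullet(\g;\C)$.
\end{cor}

\begin{proof}
By \cite{AF} the two modules are simple. Their highest weights $\lambda+\rho-\ka\rho^\vee$ and $\lambda^*+\rho+\ka\rho^\vee$ are nondegenerate. By Theorem \ref{thm:comparison},
the cohomology is that of the two simple $\ghat$-modules with these weights.

These weights are the images of $\lambda+\rho$ and $\lambda^*+\rho$ under one translation in the extended affine Weyl group. This translation keeps the positive integral roots, namely those of $\Phi_+$, positive.
So it is a product of simple reflections in non-integral roots and an automorphism of the affine Dynkin diagram. The reflections preserve the cohomology by Lemma \ref{lem:step}(2).
The automorphism preserves it by Proposition \ref{prop:tilting}, since it permutes the tilting modules. We are left with the two Weyl modules.
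For them the reduction theorem of \cite{FGZ,FS} gives the cohomology of $\g$ with coefficients in $V_\lambda\o V_\lambda^*$, where $V_\lambda$ is the finite-dimensional simple module. This is $H^\bullet(\g;\C)$.
\end{proof}

\subsection{Ghost number zero and the Verlinde algebra.}
In Example \ref{ex:ADE}, take
$$\mu=(\lambda_1^*+\rho)+\ka(\lambda_2+\rho).$$
This momentum has the form \eqref{eq:momenta}, and \eqref{eq:i3} gives $g(\mu)=0$. So each pair in $\mathbf P_+^{p-h}\times\mathbf P_+^{q-h}$ gives exactly one class of ghost number zero at this momentum.
These classes are indexed by the standard basis of the tensor product of the Verlinde algebras of levels $p-h$ and $q-h$. For $q=h$ a single Verlinde algebra remains.
This is a truncation of the kind anticipated in \cite{FS}. We have established it only additively, and it does not prove the conjectures of that paper.

Two further questions are not addressed here. We have not computed the products between the classes of Theorem \ref{thm:LZ}.
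We have also excluded degenerate weights, such as those of the model with central charge $r$ studied in \cite{BMP3}. For them \eqref{eq:free} fails, and the proof of Theorem \ref{thm:comparison} does not apply.

\end{document}
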